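\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ii{\mathrm{i}}
\newcommand\ot{\otimes}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\La{\Lambda}
\newcommand\sg{\sigma}
\newcommand\up{\uparrow}
\newcommand\dn{\downarrow}
\newcommand\so{\mathfrak{so}_4}
\newcommand\slt{\mathfrak{sl}_2}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sdim{sdim}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title[Takahashi's Equations for the Hubbard Model]
{Proof of Takahashi's Equations for\\ the One-Dimensional Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

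\begin{document}
\maketitle

\section{Introduction}

Let $u>0$ and $B,\mu\in\R$. The Hubbard chain with $L$ sites is the system of electrons with Hamiltonian
\begin{align*}
H={}&-\sum_{j=1}^{L-1}\sum_{\alpha=\up,\dn}(c_{j\alpha}^*c_{j+1,\alpha}+c_{j+1,\alpha}^*c_{j\alpha})
+4u\sum_{j=1}^L(n_{j\up}-\tfrac12)(n_{j\dn}-\tfrac12)\\
&-B\sum_{j=1}^L(n_{j\up}-n_{j\dn})-\mu\sum_{j=1}^L(n_{j\up}+n_{j\dn}-1).
\end{align*}
Its free energy $f=-\lim_L(\beta L)^{-1}\ln\tr e^{-\beta H}$ is the same for open and periodic chains. Lieb and Wu \cite{LW1} found the Bethe ansatz for this model. In 1972 Takahashi \cite{T} used the string hypothesis to express $f$ through an infinite system of nonlinear integral equations. See \cite{EFGKK} for a full account.

We recall this system. For $z\notin[-1,1]$ let $w(z)$ be the root of $w+w^{-1}=2z$ with $|w|<1$. Writing $*$ for convolution on $\R$, put
\begin{gather*}
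s(x)=\frac1{4u\cosh(\pi x/2u)},\qquad P_n(x)=\frac{nu}{\pi(x^2+n^2u^2)},\\
E_n(z)=\ii\,w(z+\ii nu)-\ii\,w(z-\ii nu),\qquad \kappa=2u+2s*E_1 .
\end{gather*}
For real $x$ one has $E_n(x)=2\re\sqrt{1-(x+\ii nu)^2}-2nu$. The unknowns are positive continuous functions $\zeta$ on $\R/2\pi\Z$ and $\eta_n^\sg$ ($n\ge1$, $\sg=\pm$) on $\R$, each with bounded logarithm. (Takahashi writes $\eta_n,\eta_n'$ for $\eta_n^+,\eta_n^-$.) Set $\ell_n^\sg=\ln(1+\eta_n^\sg)$ for $n\ge1$, and
\[
\ell_0^\sg(\sin k)=\ln\frac{1+\zeta(\pi-k)^{-\sg}}{1+\zeta(k)^{-\sg}}\quad(|k|\le\tfrac\pi2),
\qquad \ell_0^\sg(x)=0\quad(|x|>1).
\]
With $B_+=B$ and $B_-=\mu$, the equations are
\begin{align}
&\ln\zeta(k)=-2\beta\cos k-\beta\kappa(\sin k)+\bigl(s*(\ell_1^--\ell_1^+)\bigr)(\sin k),\label{tba1}\\
&\ln\eta_n^\sg=s*(\ell_{n-1}^\sg+\ell_{n+1}^\sg)\qquad(n\ge1),\label{tba2}\\
&n^{-1}\ln\eta_n^\sg\to2\beta|B_\sg|\quad\text{uniformly on $\R$ as }n\to\infty.\label{tba3}
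\end{align}
The formula for $f$ also involves the densities and the energy of Lieb and Wu:
\begin{gather*}
\rho_s(x)=\int_{-\pi}^\pi s(x-\sin k)\frac{dk}{2\pi},\qquad
\rho_c(k)=\frac1{2\pi}+\cos k\,(P_1*\rho_s)(\sin k),\\
e_0=-u-2\int_\R\rho_sE_1\,dx=-u-4\int_0^\infty\frac{J_0(y)J_1(y)}{y(1+e^{2uy})}\,dy .
\end{gather*}

Few formulas of this kind have been established rigorously. The Bose gas, which has no strings, was treated in \cite{DLP}. For the XXZ chain an integral formula for the free energy was proved at high temperature in \cite{GGKS}, and the corresponding equations were analyzed at low temperature in \cite{FGK}. Existence and uniqueness of solutions for certain finite systems were shown in \cite{HR}. The derivations that avoid strings, such as \cite{JKS} for the Hubbard model and \cite{KSS} for the XXZ chain, assume on numerical evidence that certain functions have no zeros in certain regions. For the Hubbard model the rigorous analyses in \cite{LW2,G} concern the ground state. We know of no proof of Takahashi's formula at any positive temperature.

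Our main result establishes it for all values of the parameters.

\begin{theorem}\label{th:main}
Let $u>0$, $\beta>0$ and $B,\mu\in\R$. The system \eqref{tba1}--\eqref{tba3} has exactly one solution, and
\begin{equation}\label{free}
f=e_0-\frac1\beta\int_{-\pi}^\pi\rho_c\ln(1+\zeta)\,dk-\frac1\beta\int_\R\rho_s\ln(1+\eta_1^+)\,dx .
\end{equation}
\end{theorem}

\noindent
This also determines $f$ for $u<0$, because a particle-hole transformation of the down spins replaces $(u,B,\mu)$ by $(-u,\mu,B)$. In the limit $\beta\to\infty$ we obtain the Mott gap predicted in \cite{LW1}, in the form given to it in \cite{Ov}.

\begin{corollary}\label{cor:gap}
Let $B=0$, and let $e(\mu)$ be the limit of $L^{-1}$ times the lowest eigenvalue of $H$ on the whole Fock space. Set
\[
\Delta=\frac2u\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh(\pi y/2u)}\,dy .
\]
Then $e(\mu)=e_0$ for $|\mu|\le\Delta$, and $e(\mu)<e_0$ for $|\mu|>\Delta$.
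\end{corollary}

\noindent
Thus for every $u>0$ the chemical potential jumps by exactly $2\Delta>0$ at half filling. The half filled ground state is the subject of \cite{G}, and we do not claim the value $e(0)$ as new.

The idea of the proof comes from Okado's construction of crystal bases for Kirillov-Reshetikhin (KR) modules \cite{O}. There the spectral decomposition of a complicated $R$-matrix is avoided. Instead, an exact sequence \cite{N} identifies its kernel and image at the fusion point with tensor products of KR modules. This is combined with a polarization and with the pairing between oppositely shifted modules. We apply the same scheme to the superalgebra behind the Hubbard model. We attach a fused module to the end of the chain and let $T_n^\sg(z)$ be the factor by which the partition function changes. Two exact sequences give functional relations among these factors (Lemma \ref{lem:slit} and Proposition \ref{prop:T}). By the pairing, the left side of each relation is a squared modulus, and by the polarization the right side is positive. This excludes zeros from the relevant regions, and the equations then follow from the Poisson formula. No Bethe vector is used.

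Several ingredients are known in physics. The $R$-matrix is Shastry's \cite{S}. The superalgebra, its small modules and the idea of testing the Yang-Baxter equation on two vectors are from Beisert \cite{B}. See \cite{AF,BLN} for fused $R$-matrices and \cite{MST} for their relation to free fermions. Integrable impurities go back to \cite{AJ}. Functional relations of the kind we prove were obtained in \cite{CCMT}, starting from Takahashi's equations. We give proofs of all the algebra that we need. The only results we quote are three general facts on quantum spin chains, stated in the proof of Lemma \ref{lem:limit}.

\section{Boundary terms and fusion construction}

In this section $u$ may be any nonzero real number.

\subsection{Boundary terms}

Let $V=\C^4$ be the state space of one site. Define Hermitian operators $\ga_i$ with $\{\ga_i,\ga_j\}=2\delta_{ij}$ by $c_\up=(\ga_1+\ii\ga_2)/2$ and $c_\dn=(\ga_3+\ii\ga_4)/2$. We grade $V=V_+\oplus V_-$ by the eigenvalue of
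\[
\Ga=\ga_1\ga_2\ga_3\ga_4=-(2n_\up-1)(2n_\dn-1).
\]
All tensor products are graded. An even map on adjacent factors then acts without signs, so our chains are ordinary spin chains.

The operators $M_{ij}=\ga_i\ga_j/2$ ($i\ne j$) span $\so=\slt^+\oplus\slt^-$. The space $V_\sg$ is the doublet of $\slt^\sg$, and $\slt^{-\sg}$ acts on it trivially. The Cartan elements are $J_+=(n_\up-n_\dn)/2$ and $J_-=(n_\up+n_\dn-1)/2$. Let $\phi_\sg\in V_\sg$ be a highest weight vector. On $V\ot V$ we mark the second factor by a prime and put
\[
\La=\tfrac12\sum_i\ga_i\ga_i',\qquad O(\theta)=e^{-\theta\La},\qquad h=\ii\La-u\Ga' .
\]
These operators commute with $\so$. The operator $O(\theta)$ fixes $\phi_\sg\ot\phi_\sg$, and conjugation by it sends $(\ga,\ga')$ to $(\ga\cos\theta+\ga'\sin\theta,\ \ga'\cos\theta-\ga\sin\theta)$.

Let $H_L=\sum_{j=1}^{L-1}h_{j,j+1}$. The substitution $c_{j\alpha}\mapsto\ii^jc_{j\alpha}$ turns $H_L-2BJ_+-2\mu J_-$ into $H$, except for the interaction term on the first site. That term does not affect $f$.

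Let $N',N$ be finite-dimensional $\so$-modules, and let $b'$ and $b$ be arbitrary operators on $N'\ot V$ and $V\ot N$. On $N'\ot V^{\ot L}\ot N$ we set
\[
Z_L(b',b)=\tr\exp\bigl(-\beta(b'+H_L+b-2BJ_+-2\mu J_-)\bigr),
\]
where $J_\pm$ act on all factors. We write $Z_L$ when nothing is attached to either end.

\begin{lemma}\label{lem:limit}
As $L\to\infty$, the ratio $Z_L(b',b)/Z_L$ converges locally uniformly in $\beta\ge0$, $b'$ and $b$. The limit is $\tau'(b')\tau(b)$, where $\tau'$ and $\tau$ are the limits with only the left and only the right term attached.
\end{lemma}

\begin{proof}
We use the following facts on chains with a fixed nearest neighbor interaction.
\begin{itemize}
\item[(a)] For a local operator $Y$, the series $\sum_my^m(\operatorname{ad}\mathcal H)^m(Y)/m!$ converges in norm, uniformly for bounded $y\in\C$ and for the Hamiltonians $\mathcal H$ of all finite intervals \cite[Theorem 4.2]{A1}.
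\item[(b)] If a sequence of dynamics converges strongly, then weak$^*$ limit points of their KMS states are KMS states of the limit \cite[Proposition 5.3.25]{BR}.
\item[(c)] A spin system with bounded surface energies has a unique KMS state at each temperature (\cite{A2}, \cite[Theorem 6.2.47]{BR}).
\end{itemize}
Consider two half-infinite chains. Place the left half of our $L$ sites at the beginning of the first, and the right half, in reverse order, at the beginning of the second. Let $L\to\infty$ and $\beta_L\to\beta$, and put $\mathcal H=\beta_L(H_L-2BJ_+-2\mu J_-)$ on $V^{\ot L}$. The middle bond moves to infinity, so the dynamics of $\mathcal H$ converges strongly to that of the two decoupled chains. By (b) and (c), the Gibbs states of $\mathcal H$ converge to the product of the KMS states of these two chains.

Let $Y$ be $\beta_L$ times the sum of $b'$, $b$ and the field terms on $N'$ and $N$. The ratio in question is the Gibbs expectation of $\tr_{N'\ot N}(e^{-\mathcal H-Y}e^{\mathcal H})$. Expand this operator in the Dyson series in $e^{-y\mathcal H}Ye^{y\mathcal H}$, $0\le y\le1$. By (a) it converges in norm, uniformly for bounded $b'$ and $b$, to a product of two operators, one on each half-infinite chain. The lemma follows.
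\end{proof}

In particular $\tau(b)$ is continuous in $(\beta,b)$ and entire in $b$.

\subsection{Modules}

\begin{definition}
A module is a finite-dimensional $\Z/2$-graded $\so$-module $N$, together with scalars $U\in\C^\times$, $C\in\C$ and odd operators $Q_i,S_i$ $(1\le i\le4)$. These operators transform under $\so$ like the $\ga_i$ and satisfy
\begin{gather*}
\{Q_i,Q_j\}=2(1-U^2)\delta_{ij},\qquad \{S_i,S_j\}=\frac{1-U^{-2}}{2u^2}\,\delta_{ij},\\
\{Q_i,S_j\}=2C\delta_{ij}+2\sum_{k,l}\epsilon_{ijkl}M_{kl}.
\end{gather*}
A morphism is an even map between modules with the same $U$ and $C$ that commutes with all these operators.
\end{definition}

The tensor product of two modules is a module, with
\[
Q=Q\ot1+U_1\ot Q,\quad S=S\ot1+U_1^{-1}\ot S,\quad U=U_1U_2,\quad C=C_1+C_2 .
\]

Suppose $U^2\ne1$ and choose $a$ with $a^2=1-U^2$. The $Q_i/a$ generate a Clifford algebra. Hence $N=V\ot N^\circ$ with $Q_i=a\ga_i$ and $M_{ij}=\ga_i\ga_j/2+m_{ij}$, where $m$ is an action of $\so$ on the graded space $N^\circ$. The operators
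\begin{equation}\label{hat}
\hat\ga_i=-\sum_{j,k,l}\epsilon_{ijkl}\,\ga_j\bigl(\tfrac16\ga_k\ga_l+m_{kl}\bigr)
\end{equation}
satisfy $\{\ga_i,\hat\ga_j\}=2\sum_{k,l}\epsilon_{ijkl}M_{kl}$. Therefore
\begin{equation}\label{red}
aS_i=C\ga_i+\hat\ga_i+X_i,
\end{equation}
where $X_i$ anticommutes with every $\ga_j$ and so is an odd operator on $N^\circ$. It is the constant term of $aS_i$ in the expansion in ordered monomials in the $\ga_j$. Submodules, quotients and morphisms of modules correspond to those of the triples $(N^\circ,m,X)$. Put
\[
\nu(N)=C^2+(U-U^{-1})^2/4u^2,
\]
and let $\sdim$ denote the even dimension minus the odd dimension.

\begin{lemma}\label{lem:sdim}
If $U^2\ne1$ and $|\nu(N)|$ exceeds a constant depending only on $\dim N$, then $\sdim N^\circ=0$.
\end{lemma}

\begin{proof}
Square \eqref{red} with $i=1$ and take the constant term. This gives
\begin{equation}\label{X2}
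X_1^2=-\nu(N)-\Omega,
\end{equation}
where $\Omega$, the constant term of $\hat\ga_1^2$, is a fixed polynomial in the $m_{kl}$. The square of an odd operator has supertrace zero. So $\nu(N)\sdim N^\circ$ is minus the supertrace of $\Omega$, which takes finitely many values on graded $\so$-modules of a given dimension.
\end{proof}

\subsection{KR modules and $R$-matrices}

Let $\C^n$ be the irreducible module of $\slt^\sg$, with $\slt^{-\sg}$ acting trivially. We take it to be even, although an odd $\C^n$ is also allowed when $\sg=-$. The space $V\ot\C^n$ is the sum of three nonisomorphic irreducible $\so$-modules: $\C^{n+1}\subset V_\sg\ot\C^n$, $V_{-\sg}\ot\C^n$, and $\C^{n-1}\subset V_\sg\ot\C^n$. The last is absent for $n=1$. Let $D$ act on them by $1,0,-1$, respectively.

By \eqref{hat}, $\hat\ga_i=[K,\ga_i]$ with $K=\frac12\Ga+\frac14\sum\epsilon_{ijkl}\ga_i\ga_jm_{kl}$. The second term of $K$ is $4\sg$ times the scalar product of the $\slt^\sg$-spins of $V$ and $\C^n$. On the three summands it equals $\sg(n-1)$, $0$ and $-\sg(n+1)$. Hence $K=\sg(nD-\frac12)$. Write $\ga_i=\ga_i^++\ga_i^-$, where $\ga_i^\pm$ changes $\sg D$ by $\pm1$. Then $\hat\ga_i=n(\ga_i^+-\ga_i^-)$.

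Let $p,q\in\C^\times$ satisfy
\[
p^2+p^{-2}-q^2-q^{-2}=4\ii nu .
\]
Set
\[
U=q/p,\quad g=pq,\quad C=\frac{p^2-p^{-2}-q^2+q^{-2}}{4\ii u},\quad E=\ii(p^{-2}-q^2).
\]
The condition on $p,q$ reads $(g-g^{-1})(U^{-1}-U)=4\ii nu$. Thus $U^2\ne1$ and
\begin{equation}\label{Cn}
C\pm n=g^{\pm1}a^2/(2\ii uU).
\end{equation}
We define the \emph{KR module} $W_n^\sg(p,q)$ to be $V\ot\C^n$ with $X=0$, that is,
\[
Q_i=a\ga_i,\qquad aS_i=(C+n)\ga_i^++(C-n)\ga_i^- .
\]
Splitting the Clifford relations by degree gives $\{S_i,S_j\}=2\delta_{ij}(C^2-n^2)/a^2$, which is the required value by \eqref{Cn}. The two choices of $a$ give isomorphic modules. We abbreviate $W_n^+$ to $W_n$.

Consider $W=W_n^\sg(p,q)$ and a module $W_1$ with parameters $U_1,g_1$. Put $\omega=UU_1$ and assume $\omega^2\ne1$. We identify both $W_1\ot W$ and $W\ot W_1$ with $V\ot V\ot\C^n$ by moving $\C^n$ to the right. In either product call the factors I and II. With a fixed choice of $\sqrt{1-\omega^2}$, define the \emph{angle} $\theta$ of the product by
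\[
\cos\theta=a_{\rm I}/\sqrt{1-\omega^2},\qquad \sin\theta=U_{\rm I}a_{\rm II}/\sqrt{1-\omega^2}.
\]
Then $O(\theta)^{-1}Q_iO(\theta)=\sqrt{1-\omega^2}\,\ga_i$. In this way $O(\theta)$ identifies the space $N^\circ$ of the product with $V\ot\C^n$.

\begin{lemma}\label{lem:X}
Decompose $\ga_i$ on $V\ot\C^n$ into components that change $\sg D$ by $d=\pm1$ and $\Ga/2$ by $d'=\pm1$. Up to a common nonzero constant, $X_i$ is obtained by multiplying these components by
\[
g^d-\omega g_1^{d'}\quad\text{for }W_1\ot W,\qquad g_1^{d'}-\omega g^d\quad\text{for }W\ot W_1 .
\]
\end{lemma}

\begin{proof}
We have
\[
\sqrt{1-\omega^2}\,S=(C_{\rm I}\ga+\hat\ga)/\cos\theta+(C_{\rm II}\ga'+\hat\ga')/\sin\theta,
\]
where each hat is taken in its own factor. Conjugating by $O(\theta)^{-1}$ and taking the constant term amounts to the substitution $\ga\mapsto-\ga'\sin\theta$, $\ga'\mapsto\ga'\cos\theta$. The linear terms acquire the factors $-\tan\theta$ and $\cot\theta$. The two cubic terms together acquire $\cos^3\theta/\sin\theta-\sin^3\theta/\cos\theta=\cot\theta-\tan\theta$. Hence
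\[
X=\cot\theta\;a_{\rm II}S_{\rm II}-\tan\theta\;a_{\rm I}S_{\rm I},
\]
where $S_{\rm I}$ and $S_{\rm II}$ now act through the same copy of $V$. The claim follows from \eqref{Cn}, the constant being $a_{\rm I}a_{\rm II}/(2\ii u\omega)$.
\end{proof}

For small $t$ let $g_t=1+2\ii ut+O(t^2)$ be the holomorphic solution of $(g_t-g_t^{-1})(1-t^2)=4\ii ut$. For $t\ne0$ let $V_t$ be the module $W_1$ with $U=t$, $g=g_t$ and $a$ close to $1$. When $t\ne0$ is small, none of the coefficients in Lemma \ref{lem:X} vanishes, so $V_t\ot W$ and $W\ot V_t$ are simple. Let $\theta$ and $\tilde\theta$ be their angles, with $\sqrt{1-\omega^2}$ close to $1$. Let $F$ act on the part $D=j$ of $V\ot\C^n$ by
\[
F_0=1,\qquad F_j=\frac{g_t^\sg-tUg^{\sg j}}{g^{\sg j}-tUg_t^\sg}\quad(j=\pm1).
\]
The ratio of the two coefficients in Lemma \ref{lem:X} is inverted by $(d,d')\mapsto(-d,-d')$. Therefore $F$ intertwines the two operators $X$, and
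\begin{equation}\label{R}
R_W(t)=e^{-\ii\sg ut}\,O(\tilde\theta)(1\ot F)O(\theta)^{-1}:\ V_t\ot W\longrightarrow W\ot V_t
\end{equation}
is an isomorphism. As a linear map it is holomorphic and invertible at $t=0$. For tensor products we put $R_{N\ot N'}=(1\ot R_{N'})(R_N\ot1)$. Whenever $R_N$ is defined we set
\[
b_N=\ii R_N(0)^{-1}\dot R_N(0)\in\operatorname{End}(V\ot N),\qquad \tau(N)=\tau(b_N),
\]
where the dot is $d/dt$. Multiplying $R_N$ by an invertible scalar function of $t$ adds a constant to $b_N$.

In \eqref{R} we have $\theta=at+O(t^2)$, with the $a$ of $W$, while $\tilde\theta$ is even in $t$. Moreover $\ii\dot F_j/F_j=-2\sg u+\sg jE$ at $t=0$ for $j=\pm1$. Hence
\begin{equation}\label{b}
b_W=\ii a\La-u\Ga'+\sg ED .
\end{equation}
The map $R(t,t')=R_{V_{t'}}(t)$ is holomorphic at $(0,0)$. It satisfies $R(0,0)=1$, and $\ii\,\partial_tR(0,0)=h$ by \eqref{b}.

\begin{lemma}\label{lem:gen}
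Let $N$ be a product of two modules of type $W_1$, and assume $U^2\ne1$ on $N$. For small $t\ne0$, a morphism from $V_t\ot N$ that kills $\phi_+^{\ot3}$ and $\phi_-^{\ot3}$ is zero.
\end{lemma}

\begin{proof}
The image $I$ has no vector with $J_+=3/2$ or $J_-=3/2$. So $I^\circ$ is a quotient of the graded $\so$-module $V\ot V$ that has no vector with $J_+=1$ or $J_-=1$. It is thus a sum of at most two trivial modules, which are even, and at most two four-dimensional modules, which are odd. In particular $\sdim I^\circ\ne0$ unless $I=0$. On the other hand, $t^2\nu(V_t\ot N)\to(U^{-2}-1)/4u^2\ne0$ as $t\to0$. Now apply Lemma \ref{lem:sdim}.
\end{proof}

\subsection{Fusion construction}

For $W_n(p,q)$ and $W_1(q,r)$ we have $g_1=\omega g$. By Lemma \ref{lem:X}, the summand $\C^{n+1}\subset V\ot\C^n$ gives a submodule for one order of the factors and a quotient for the other. We obtain an injection and a surjection
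\begin{equation}\label{fusion}
\begin{aligned}
\iota&:W_{n+1}(p,r)\longrightarrow W_1(q,r)\ot W_n(p,q),\\
\pi&:W_n(p,q)\ot W_1(q,r)\longrightarrow W_{n+1}(p,r).
\end{aligned}
\end{equation}
For $n=1$ the cokernel of $\iota$ has $N^\circ=V_-$ and $X=0$. So there is an exact sequence
\begin{equation}\label{ses}
0\longrightarrow W_2^+(p,r)\longrightarrow W_1(q,r)\ot W_1(p,q)\longrightarrow W_2^-(p,r)\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:fusion}
\begin{itemize}
\item[(1)] Each map in \eqref{fusion} and \eqref{ses} commutes with the $R$-matrices up to a scalar function that is holomorphic and nonzero at $t=0$.
\item[(2)] For $N=W_n(p,q)$ and small $t,t'$ we have
\begin{equation}\label{ybe}
\begin{split}
&(R_N(t')\ot1)(1\ot R_N(t))(R(t,t')\ot1)\\
&\qquad=(1\ot R(t,t'))(R_N(t)\ot1)(1\ot R_N(t')).
\end{split}
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(1) The source or the target of the map is a KR module $W=W_m^\sg$. After tensoring with $V_t$, the weight $J_\sg=(m+1)/2$ has multiplicity one in both source and target. Choose the scalar so that the two composites to be compared agree on this weight space. Their difference is either a morphism from the simple module $V_t\ot W$ that is not injective, or a morphism to the simple module $W\ot V_t$ that is not surjective. Hence it is zero.

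(2) Let $n=1$. Both sides are morphisms, and they multiply $\phi_\pm^{\ot3}$ by the same three scalars. By Lemma \ref{lem:gen} they agree for each small $t'\neq0$ and all sufficiently small $t$. By analyticity they agree near $(0,0)$. The identity \eqref{ybe} passes to tensor products and is unaffected by scalar factors. So the general case follows by induction from $\iota$ and (1).
\end{proof}

The next proposition converts exact sequences into functional relations.

\begin{proposition}\label{prop:key}
\begin{itemize}
\item[(i)] If the maps in an exact sequence $0\to N'\to N\to N''\to0$ commute with the $R$-matrices, then $\tau(N)=\tau(N')+\tau(N'')$.
\item[(ii)] If $N=W_n(p,q)$ and $N'$ is a KR module, then $\tau(N\ot N')=\tau(N)\tau(N')$.
\end{itemize}
\end{proposition}

\begin{proof}
In (i) the operator $b_N$ is block triangular, and so the traces add.

For (ii) write $R=R_N(0)$, $b=b_N$ and $b'=RbR^{-1}$. The derivative of \eqref{ybe} in $t$ at $t=t'=0$ can be written as
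\[
(1\ot R)(h\ot1+1\ot b)(1\ot R)^{-1}=b\ot1+(R\ot1)^{-1}(1\ot h)(R\ot1).
\]
Let $\mathcal R:V^{\ot L}\ot N\to N\ot V^{\ot L}$ be the product of $L$ copies of $R$. It commutes with $J_\pm$. By the last identity and induction on $L$,
\[
\mathcal R(H_L+b)\mathcal R^{-1}=b'+H_L .
\]
Hence $\tau'(b')=\tau(N)$. Next, $b_{N\ot N'}=b\ot1+(R\ot1)^{-1}(1\ot b_{N'})(R\ot1)$. So $\mathcal R\ot1$ conjugates $H_L+b_{N\ot N'}$ into $b'+H_L+b_{N'}$, and Lemma \ref{lem:limit} gives the claim.
\end{proof}

\section{Free energy of the Hubbard chain}

\subsection{The functions $T_n^\sg$}

Let $W_n^\sg[z]$ be the KR module with $p^{-2}=w(z+\ii nu)$ and $q^2=w(z-\ii nu)$, and put
\[
T_n^\sg(z)=\tau(W_n^\sg[z]).
\]
Conjugation by $\Ga'$ changes the sign of $a$ in \eqref{b}. Thus $T_n^\sg$ is an entire function of
\[
a^2=1-w(z+\ii nu)w(z-\ii nu)\quad\text{and}\quad E=E_n(z).
\]
It is therefore holomorphic on the Riemann sphere cut along the two slits $[-1,1]\pm\ii nu$, and continuous up to each side of the slits. It is jointly continuous in $z$ and $\beta\ge0$, and equals $4n$ at $\beta=0$.

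The space $V\ot\C^n$ has a positive definite Hermitian form for which $\ga_i$, $J_\pm$ and $D$ are Hermitian. This form plays the role of the polarization. It makes the operators \eqref{b} at $z$ and at $\bar z$ adjoint to each other, so
\begin{equation}\label{conj}
T_n^\sg(\bar z)=\overline{T_n^\sg(z)}.
\end{equation}
For $x\in\R\cup\{\infty\}$ the operator \eqref{b} is Hermitian of norm at most $4+|u|$. Put $\chi_n(y)=\sinh ny/\sinh y$. The min-max principle gives
\begin{equation}\label{pos}
T_n^\sg(x)>0,\qquad \ln T_n^\sg(x)=\ln\chi_n(\beta B_\sg)+O(1),
\end{equation}
uniformly in $n$ and $x$.

For $n=1$ the operators \eqref{b} with $\sg=+$ and $\sg=-$ differ by the constant $E$. At $z=\infty$ both equal $h$, so that $T_1^\sg(\infty)=\lim Z_{L+1}/Z_L$. Hence
\begin{equation}\label{T1}
T_1^-=e^{\beta E_1}T_1^+,\qquad T_1^\pm(\infty)=e^{-\beta f}.
\end{equation}

\subsection{Functional relations}

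From now on $u>0$. Let $\Sigma$ be the sphere cut along $[-1,1]\pm\ii u$, with the two sides of each slit attached as boundary. It is a compact annulus. We parametrize its upper boundary circle by $z_k=\sin k+\ii u$, taken on the upper side if $\cos k>0$ and on the lower side if $\cos k<0$. Then $w(z_k-\ii u)=\sin k-\ii\cos k$. Define
\begin{equation}\label{zeta}
\zeta(k)=e^{-\beta(2\cos k+2u+E_2(x))}\,T_2^-(x)/T_2^+(x),\qquad x=\sin k .
\end{equation}

\begin{lemma}\label{lem:slit}
With $x=\sin k$ we have
\[
|T_1^\sg(z_k)|^2=e^{-\sg\beta(u+E_2(x))}\,T_2^{-\sg}(x)\bigl(1+\zeta(k)^{-\sg}\bigr).
\]
\end{lemma}

\begin{proof}
Use \eqref{ses} with $p^{-2}=w(x+2\ii u)$, $q^2=\sin k-\ii\cos k$ and $r^2=w(x-2\ii u)$. Its middle term is $N=W_1[\bar z_k]\ot W_1[z_k]$. The two values of $E$ add up to
\begin{equation}\label{Esum}
2\re E_1(z_k)=E_2(x)-2\cos k .
\end{equation}
By Lemma \ref{lem:fusion} (1), $b_N$ induces on the two outer terms their own operators \eqref{b} plus constants. We read off the constants on $\phi_\pm^{\ot3}$, where the eigenvalues coming from the two factors add.

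On $\phi_+^{\ot3}$ the eigenvalue of $b_N$ is $-2u+E_2-2\cos k$, while \eqref{b} for $W_2^+$ gives $-u+E_2$. On $\phi_-^{\ot3}$ it is $2u$, while \eqref{b} for $W_2^-$ gives $u-E_2$. Proposition \ref{prop:key} and \eqref{conj} now yield
\[
|T_1^+(z_k)|^2=e^{\beta(u+2\cos k)}T_2^+(x)+e^{-\beta(u+E_2(x))}T_2^-(x).
\]
This is the case $\sg=+$. The other case follows from \eqref{T1} and \eqref{Esum}.
\end{proof}

We need two more statements, whose proofs occupy sections \ref{sec:pr1} and \ref{sec:pr2}.

\begin{proposition}\label{prop:T}
For $n\ge2$, $\sg=\pm$ and $x\in\R$,
\[
|T_n^\sg(x+\ii u)|^2=T_{n-1}^\sg(x)T_{n+1}^\sg(x)+|T_1^\sg(x+\ii nu)|^2 .
\]
\end{proposition}

\begin{proposition}\label{prop:unique}
The system \eqref{tba1}--\eqref{tba3} has at most one solution.
\end{proposition}

We can now locate the zeros.

\begin{lemma}\label{lem:zeros}
For $n\ge2$, $T_n^\sg$ has no zero in the strip $|\im z|\le u$. The function $T_1^\sg$ has no zero on $\Sigma$ and has a single-valued logarithm there.
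\end{lemma}

\begin{proof}
Let $\beta$ vary from $0$ to its given value. By Proposition \ref{prop:T}, \eqref{conj} and \eqref{pos}, the function $T_n^\sg$ never vanishes on the two lines $\im z=\pm u$. By \eqref{pos} and continuity it never vanishes in some fixed neighborhood of $\infty$. By the argument principle, the number of its zeros in the strip does not depend on $\beta$. At $\beta=0$ there are none.

Likewise, by Lemma \ref{lem:slit}, $T_1^\sg$ never vanishes on the two boundary circles of $\Sigma$. Its winding number along each circle is thus zero for all $\beta$. This proves the second assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Proposition \ref{prop:unique} it is enough to construct one solution and to verify \eqref{free} for it. If $v$ is bounded and harmonic in the strip $|\im z|<u$ and continuous on its closure, then
\begin{equation}\label{poisson}
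v=s*\bigl(v(\cdot+\ii u)+v(\cdot-\ii u)\bigr)\quad\text{on }\R .
\end{equation}
In particular $\int s=1/2$, $E_2=s*(E_1+E_3)$ and $P_2=s*(P_1+P_3)$.

Let $\zeta$ be given by \eqref{zeta}. For $n\ge1$ put
\[
G_n^\sg(x)=\ln|T_1^\sg(x+\ii nu+\ii0)|^2,\qquad \eta_n^\sg=T_n^\sg\,T_{n+2}^\sg\,e^{-G_{n+1}^\sg}.
\]
By Lemma \ref{lem:zeros} the $G_n^\sg$ are bounded uniformly in $n$. So \eqref{pos} shows that $\ln\eta_n^\sg$ is bounded and that \eqref{tba3} holds. For every $n\ge1$ we have
\[
\ell_{n-1}^\sg(x)+G_n^\sg(x)=\ln|T_n^\sg(x+\ii u-\ii0)|^2 .
\]
For $n\ge2$ this is Proposition \ref{prop:T}. For $n=1$ it follows by comparing Lemma \ref{lem:slit} at $k$ and at $\pi-k$. By Lemma \ref{lem:zeros} we may apply \eqref{poisson} to $\ln|T_n^\sg|$ and to the translates of $\ln|T_1^\sg|$ above the upper slit. We get
\begin{equation}\label{lnT}
\ln T_n^\sg=s*(\ell_{n-1}^\sg+G_n^\sg),\qquad G_{n+1}^\sg=s*(G_n^\sg+G_{n+2}^\sg)\qquad(n\ge1).
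\end{equation}
Substituting these into the definition of $\eta_n^\sg$ gives \eqref{tba2}. By \eqref{T1},
\begin{equation}\label{G2}
G_2^--G_2^+=\beta(E_3-E_1).
\end{equation}
Substituting \eqref{lnT} with $n=2$ and \eqref{G2} into \eqref{zeta} gives \eqref{tba1}.

It remains to compute $f$. Split $\log T_1^-$ by Cauchy's formula into the contributions of the two slits. Using \eqref{conj} and \eqref{T1} we obtain
\[
\ln|T_1^-(z)|^2=-2\beta f+v(z-\ii u)+v(\bar z-\ii u).
\]
Here $v$ is harmonic off $[-1,1]$, continuous up to both sides of this segment, and zero at $\infty$. Let $v_\pm(x)=v(x\pm\ii0)$. Then $v(x\pm\ii nu)=(P_n*v_\pm)(x)$ and $v_--v_+=\ell_0^-$. Evaluating all functions of $x$ at $\sin k$, we have
\begin{align*}
\ln|T_1^-(z_k)|^2&=-2\beta f+v(z_k-\ii u)+P_2*v_-,\\
s*G_2^-&=-\beta f+s*P_1*v_++s*P_3*v_- .
\end{align*}
Subtract the second line from the first. By Lemma \ref{lem:slit}, \eqref{lnT} and \eqref{G2} the result is
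\[
\beta(u+2s*E_1)+s*\ell_1^++\ln(1+\zeta(k))=-\beta f+v(z_k-\ii u)+s*P_1*\ell_0^- .
\]
Now average over $k$. The term $v(z_k-\ii u)$ has mean zero, since as a function of $w$ it is harmonic in the unit disc and vanishes at the origin. For bounded $\psi$, the mean of $(s*\psi)(\sin k)$ is $\int\rho_s\psi$. Finally,
\[
\int_\R(P_1*\rho_s)\,\ell_0^-\,dx=-\int_{-\pi}^\pi\cos k\,(P_1*\rho_s)(\sin k)\ln(1+\zeta(k))\,dk .
\]
These three facts give \eqref{free}. \qed

\subsection{Proof of Corollary \ref{cor:gap}}

Let $\psi_\pm(z)=(1-z^2)^{\pm1/2}$ on the strip $|\im z|\le u$, cut along the real points with $|z|\ge1$. For $|x|<1$, integrating $\psi_\pm(z)/\sinh(\pi(z-x)/2u)$ over the boundary of this region gives
\[
2\bigl(s*\re\psi_\pm(\cdot+\ii u)\bigr)(x)-\psi_\pm(x)
=\pm\frac1{2u}\int_{|y|>1}\frac{(y^2-1)^{\pm1/2}}{\sinh(\pi|y-x|/2u)}\,dy .
\]
For the lower sign the first term is $2\pi(P_1*\rho_s)(x)$, so $\rho_c>0$. For the upper sign the first term is $\kappa(x)/2$, and the right side is even and convex in $x$. Hence $c(k)=2\cos k+\kappa(\sin k)$ has minimum $c(\pi)=\Delta$.

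The constants $\ell_n=2\ln\chi_{n+1}(\beta B_\sg)$ solve \eqref{tba2} and \eqref{tba3} with $\ell_0=0$. Let $r_n$ be the supremum of the positive part of $\ell_n^\sg-\ell_n$. The function $y\mapsto\ln(1+e^y)$ has derivative in $(0,1)$, so \eqref{tba2} gives $2r_n\le r_{n-1}+r_{n+1}$. Also $r_n=o(n)$. Such a sequence is nonincreasing, and so $r_1\le r_0$. The same holds for the negative part.

By \eqref{tba1}, $\zeta(\pi-k)\ge\zeta(k)$ for $|k|\le\pi/2$. Thus $\ell_0^+\le0\le\ell_0^-\le\ln(1+\zeta_*)$, where $\zeta_*=\max\zeta$. For $B=0$ we conclude that
\[
0\le\ell_1^+\le\ln4,\qquad 0\le\ell_1^--2\ln(2\cosh\beta\mu)\le\ln(1+\zeta_*).
\]
Then \eqref{tba1} gives
\[
e^{-\beta c(k)}\cosh\beta\mu\le\zeta(k)\le2e^{-\beta c(k)}\cosh\beta\mu\,\sqrt{1+\zeta_*}.
\]
Since $|f-e(\mu)|\le\beta^{-1}\ln4$, we may let $\beta\to\infty$ in \eqref{free}. If $|\mu|\le\Delta$, the upper bound yields $\zeta_*<5$, and therefore $e(\mu)=e_0$. If $|\mu|>\Delta$, the lower bound yields
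\[
e(\mu)\le e_0-\int_{-\pi}^\pi\rho_c(k)\max(|\mu|-c(k),0)\,dk<e_0 .
\]
This proves the corollary. \qed

\section{Proof of Proposition \ref{prop:T}}\label{sec:pr1}

By \eqref{conj} it suffices to prove
\begin{equation}\label{Tsys}
T_n^\sg(z-\ii u)T_n^\sg(z+\ii u)=T_{n-1}^\sg(z)T_{n+1}^\sg(z)+T_1^\sg(z+\ii nu)T_1^\sg(z-\ii nu).
\end{equation}
Changing the sign of $\ga_4$ on every site reverses $\Ga$ and exchanges $\slt^+$ and $\slt^-$. Hence $T_n^-$ for the parameters $(u,B,\mu)$ equals $T_n^+$ for $(-u,\mu,B)$. We may therefore take $\sg=+$, provided that we allow both signs of $u$. By analytic continuation we may also assume that $|z|$ is large.

Choose $p_0,p_1,q_0,q_1$ with
\begin{align*}
p_0^{-2}&=w(z+\ii(n+1)u),&p_1^{-2}&=w(z+\ii(n-1)u),\\
q_0^2&=w(z-\ii(n-1)u),&q_1^2&=w(z-\ii(n+1)u).
\end{align*}
The three terms of \eqref{Tsys} are the values of $\tau$ on
\begin{gather*}
N=W_n(p_1,q_1)\ot W_n(p_0,q_0),\qquad N'=W_{n-1}(p_1,q_0)\ot W_{n+1}(p_0,q_1),\\
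N''=W_1(p_0,p_1^{-1})\ot W_1(q_0^{-1},q_1).
\end{gather*}
These modules have the same $U$ and $C$. As $z\to\infty$ we have $C=O(z)$, while $|U|^{-1}$ is of order $|z|^2$. So $|\nu|$ is large. In all three modules the parity is $(-1)^{2J_-}$.

Passing through $W_{n-1}(p_1,q_0)\ot W_1(q_0,q_1)\ot W_n(p_0,q_0)$, define
\[
\Phi=(\pi\ot1)(1\ot\iota):N'\longrightarrow N .
\]
By Proposition \ref{prop:key}, it is enough to show that $\Phi$ fits into an exact sequence $0\to N'\to N\to N''\to0$ whose maps commute with the $R$-matrices. We do this in three lemmas. They use the following form of the eigenvalues of $F$ for $W_m(p,q)$:
\begin{equation}\label{AA}
F_1=\frac{A'(q)}{A(p)},\quad F_{-1}=\frac{A'(p^{-1})}{A(q^{-1})},
\qquad A(p)=p-\frac{tg_t}p,\quad A'(q)=\frac{g_t}q-tq .
\end{equation}

\begin{lemma}
The map $\Phi$ is injective and commutes with the $R$-matrices.
\end{lemma}

\begin{proof}
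The operator $\La$ exchanges $\phi_-\ot V_+$ and $V_+\ot\phi_-$. These are the states of two sites with one hole, and $\La^2=-1$ on them. Hence for $v\in V_+$
\[
O(\theta)(\phi_-\ot v)=\cos\theta\;\phi_-\ot v+\lambda\sin\theta\;v\ot\phi_-,
\]
with a constant $\lambda\ne0$. The map $\iota$ is an inclusion followed by $O(\theta)$, and $\pi$ is $O(\tilde\theta)^{-1}$ followed by a projection, where $\theta$ and $\tilde\theta$ are the angles of the products involved. The map $\pi$ kills the vectors with $J_-=1$. So on the subspace $J_-=1$ of $N'$, the map $\Phi$ is the nonzero number $\lambda\sin\theta\cos\tilde\theta$ times the $\slt$-map
\[
\C^{n-1}\ot\C^{n+1}\longrightarrow\C^{n-1}\ot\C^2\ot\C^n\longrightarrow\C^n\ot\C^n .
\]
Realize the source as the polynomials of bidegree $(n-2,n)$ in $(\xi,\xi')\in\C^2\times\C^2$. The last map is then a nonzero multiple of $\xi\cdot\partial_{\xi'}$. This is the raising operator of an $\slt$-triple applied to vectors of negative weight, so it is injective.

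Thus $I=\ker\Phi$ has no vector with $J_-=1$. Then $I^\circ$ has no vector with $J_-=1/2$, so it is purely even. By Lemma \ref{lem:sdim}, $I=0$.

By Lemma \ref{lem:fusion} (1), $\Phi$ commutes with the $R$-matrices up to a scalar function. To find it, look at the vector of highest $J_+$-weight. The product of the two eigenvalues $F_1$ is $A'(q_0)A'(q_1)/A(p_0)A(p_1)$ for both $N$ and $N'$. Hence the scalar is $1$.
\end{proof}

\begin{lemma}
The cokernel $Y$ of $\Phi$ is isomorphic to $N''$ as a module.
\end{lemma}

\begin{proof}
Since $\chi_n^2-\chi_{n-1}\chi_{n+1}=1$, both $Y^\circ$ and $(N'')^\circ$ are isomorphic to $V$ as graded $\so$-modules. The vector representation occurs once in each of $\operatorname{Hom}(V_\mp,V_\pm)$. So in both modules $X_i=x_+\ga_i^++x_-\ga_i^-$ for some scalars $x_\pm$. By \eqref{X2} the product $x_+x_-=X_1^2$ is the same for the two modules, and it is nonzero because $|\nu|$ is large. Rescaling $V_+$ now identifies them.
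\end{proof}

\begin{lemma}
Under this isomorphism the map $R_Y$ induced by $R_N$ equals $R_{N''}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gen} it suffices to compare the two maps on $\phi_\pm^{\ot3}$. Since $F_0=1$, the map $R_N$ sends $\phi_-\ot y$ to $e^{-2\ii ut}y\ot\phi_-$ for every $y\in N$ with $J_-=1$. The same holds for $N''$. This settles the vector $\phi_-^{\ot3}$.

For $\phi_+^{\ot3}$ we use determinants. Let $\mathcal G$ be the multiplicative group of invertible holomorphic germs at $t=0$. We write it additively, with $[\psi]$ denoting the element $\psi$. For a module $I$ with an $R$-matrix, follow $R_I$ by the ungraded flip $I\ot V\to V\ot I$. Let $\delta_j$ be the determinant of the resulting operator on the subspace $2J_+=j$, and put
\[
d(I)=\sum_j[\delta_j]\,e^{jy}\in\mathcal G\ot\Z[e^{\pm y}],\qquad \chi_I=\tr_Ie^{2yJ_+}.
\]
Then $d$ is additive in exact sequences, and $d(I\ot I')=d(I)\chi_{I'}+\chi_Id(I')$.

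The operator $\La$ anticommutes with $\Ga\ot1$, so $O(\theta)$ has determinant $1$ on each weight space. By \eqref{R} we have $\chi_{W_m}=\chi_V\chi_m$ and
\[
d(W_m(p,q))=\chi_V\bigl(\chi_{m+1}[F_1]+\chi_{m-1}[F_{-1}]\bigr)+\chi_md_* .
\]
Here $d_*$ comes from the flip and from $e^{-\ii ut}$, and it does not depend on $m,p,q$. Insert this and \eqref{AA} into $d(Y)=d(N)-d(N')$, and use
\[
\chi_n\chi_{n+1}-\chi_{n-1}\chi_{n+2}=\chi_n\chi_{n-1}-\chi_{n+1}\chi_{n-2}=\chi_2 .
\]
The terms with $A(p_1)$, $A'(q_0)$, $A'(p_0^{-1})$ and $A(q_1^{-1})$ cancel. What remains is
\[
d(Y)=\chi_V^2\chi_2\left(\left[\frac{A'(p_1^{-1})}{A(p_0)}\right]+\left[\frac{A'(q_1)}{A(q_0^{-1})}\right]\right)+2\chi_Vd_*=d(N'').
\]
The coefficient of $e^{3y}$ is the eigenvalue on $\phi_+^{\ot3}$. So the two maps agree on this vector as well.
\end{proof}

This establishes \eqref{Tsys}, and with it Proposition \ref{prop:T}.

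\section{Proof of Proposition \ref{prop:unique}}\label{sec:pr2}

Take two solutions, and write $\delta$ for the difference of corresponding quantities. We first construct functions that play the roles of $\delta\ln|T_n^\sg|$.

\begin{lemma}
There is a continuous real function $v$ on $\Sigma$, harmonic in the interior and with $v(\bar z)=v(z)$, such that
\begin{equation}\label{fix}
2v(z_k)=\bigl(s*(\delta\ell_1^++G_2)\bigr)(\sin k)+\delta\ln(1+\zeta(k)),
\end{equation}
where $G_n(x)=2v(x+\ii nu+\ii0)$.
\end{lemma}

\begin{proof}
Every continuous function $\psi(k)$ determines a unique symmetric harmonic $v$ with $2v(z_k)=\psi(k)$. By the maximum principle $\|s*G_2\|_\infty\le\frac12\|\psi\|_\infty$. So \eqref{fix} is a fixed point equation for a contraction.
\end{proof}

By \eqref{tba1}, $\delta\ln\zeta$ depends only on $\sin k$, and so $\delta\ell_0^+=\delta\ell_0^-$. Comparing \eqref{fix} at $k$ and at $\pi-k$ gives $\delta\ell_0^\sg+G_1=2v(\cdot+\ii u-\ii0)$. Define
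\[
v_n^\sg=s*(\delta\ell_{n-1}^\sg+G_n)\qquad(n\ge1).
\]
By \eqref{poisson}, $v_1^\sg$ is the restriction of $v$ to $\R$, and $G_{n+1}=s*(G_n+G_{n+2})$. Therefore \eqref{tba1} and \eqref{tba2} become
\begin{equation}\label{lin}
\delta\ln\zeta(k)=(v_2^--v_2^+)(\sin k),\qquad \delta\ln\eta_n^\sg=v_n^\sg+v_{n+2}^\sg-G_{n+1}.
\end{equation}
Put $r_1=\max_\Sigma|v|$, and $r_n=\max_\sg\|v_n^\sg\|_\infty$ for $n\ge2$. By \eqref{tba3} we have $r_n=o(n)$.

\begin{lemma}
We have $2r_1\le r_2$, and $2r_n\le\max(r_{n-1}+r_{n+1},\,2r_1)$ for $n\ge2$.
\end{lemma}

\begin{proof}
For a positive quantity $\eta$, the mean value theorem gives $\delta\ln(1+\eta)=\vartheta\,\delta\ln\eta$ at each point, with $0\le\vartheta\le1$. By \eqref{fix} and \eqref{lin}, the number $2v(z_k)$ is thus a convex combination of $v_2^+(\sin k)$ and $v_2^-(\sin k)$. The maximum principle gives the first inequality.

In the same way, for $n\ge2$ the function $\delta\ell_{n-1}^\sg+G_n$ is at each point a convex combination of $v_{n-1}^\sg+v_{n+1}^\sg$ and $G_n$. Since $s>0$ and $\int s=1/2$, the second inequality follows.
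\end{proof}

Suppose that some $r_n$ is nonzero. Since $r_n/n\to0$, there is a largest index $n$ at which $r_n/n$ attains its maximum. The first inequality shows that $n\ge2$. By the choice of $n$ we have $r_{n-1}+r_{n+1}<2r_n$ and $r_1<r_n$. This contradicts the second inequality. Hence all $r_n$ vanish, and by \eqref{lin} the two solutions coincide. \qed

\end{document}
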